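\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newcommand{\cx}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\Hol}{\mathrm{Hol}}
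\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}

\begin{document}

\title[Relative GW in complex bordism]{GW invariants in complex bordism relative normal crossing divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define GW invariants of a closed symplectic manifold $X$ relative a symplectic normal crossing divisor $V$ with values in complex bordism, and therefore also in connective K-theory and in integral homology. The construction applies in every genus and allows the branches of $V$ to cross themselves. It extends the homology class that Ionel defined when all domains are stable and have no automorphisms. The main step is to construct an Euler class in complex bordism for bundles over singular algebraic quotient stacks, and to prove that it is unchanged by stabilization.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

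In \cite{I}, Ionel defined the GW invariant of a closed symplectic manifold $X$ relative a normal crossing divisor $V$, extending the theory of \cite{IP} and \cite{LR} for smooth divisors. Fix a class $A\in H_2(X)$, an Euler characteristic $\chi$ for the domains, and a sequence $s$ prescribing the orders of contact of $\ell$ marked points with the local branches of $V$. Her main result \cite[Theorem 8.1]{I} provides a compact moduli space with a continuous map
\begin{equation}\label{stEv}
\st\times\Ev:\ \oM_{A,\chi,s}(X,V)\longrightarrow \oM_{\chi,\ell}\times\PP_s(NV).
\end{equation}
Here $\st$ records the domain, and $\Ev$ records the image of each marked point together with the weighted projectivization of the leading coefficients normal to $V$. For generic parameters the image defines a deformation invariant homology class of dimension
\begin{equation}\label{dim}
d=2c_1(TX)A+(\dim X-6)\frac\chi2+2\ell-2A\cdot V .
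\end{equation}
This is proved under the assumption \cite[Remark 2.2]{I} that all domains are stable and have no automorphisms. The usual virtual methods remove that assumption, but they produce classes with rational coefficients only.

In this paper we remove the assumption and strengthen the conclusion. For every normal crossing divisor and all $A,\chi,s$ we construct a class
\begin{equation}\label{GWMU}
GW^{MU}_{A,\chi,s}(X,V)\in MU_d\big(\oM_{\chi,\ell}\times\PP_s(NV)\big).
\end{equation}
So the invariant is represented by a closed stably almost complex {\em manifold}, and it gives a relative invariant in every complex oriented homology theory. Once an algorithm for resolving singularities is fixed, \eqref{GWMU} depends only on the deformation class of $(X,V,\omega)$. Its images in connective K-theory and in integral homology do not depend on the algorithm either. Under Ionel's assumption the integral class is the class of the top stratum, as in \cite{I}. In general it differs from the rational virtual class by a class supported on maps with automorphisms. The precise statement is Theorem \ref{main}. Complex bordism cannot be replaced there by framed, special unitary or spin bordism (Example \ref{ex.sharp}).

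There are two obstacles to representing the moduli space by a manifold. One is the presence of automorphisms, which already occurs in the absolute theory. The other is special to the relative theory: the gluing parameters at different nodes satisfy monomial relations, so the compactified moduli space can be singular even when it is cut transversally.

We first move the second problem into algebraic geometry. In Section \ref{s1} we deform $J$ until the branches of $V$ are cut out by pseudoholomorphic sections of line bundles. Pulling these back sends a map to a curve with line bundles and sections. The contact conditions then define an algebraic variety $Z$, which does not depend on the geometry of $X$ and is described in Section \ref{s3}. In Section \ref{s4} we show that a thickening of the moduli space is a submersion over $Z$. This needs only the gluing theorem for ordinary nodal curves.

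We then treat both obstacles at once. In Section \ref{s5} we define an Euler class in complex bordism for a continuous section of an algebraic bundle over a singular quotient stack. In Section \ref{s6} we show that the thickening has an algebraic model of this kind, unique up to operations that preserve the Euler class. The invariant is defined in Section \ref{s7}, where we also use its integrality to bound the fundamental group of $X\setminus V$.

\medskip
Several other works overlap with this one. Rational invariants relative normal crossing divisors were constructed in algebraic geometry in \cite{GS} and \cite{AC}, and for exploded manifolds by B.~Parker \cite{P1}. Farajzadeh-Tehrani \cite{FT1}, \cite{FT2} developed a compactification and a deformation theory for simple normal crossing symplectic divisors. The idea of working over the stack of curves with line bundles and sections is taken from algebraic log GW theory, in particular from Abramovich and Wise \cite{AW}. Our thickening is a variant of the global Kuranishi charts of \cite{AMS1}, \cite{AMS2} and \cite{HS}.

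Integer counts were proposed by Fukaya and Ono \cite{FO}. Parker's preprint \cite{P2} works out their proposal for a large class of exploded manifolds, so integer relative counts should be credited to it. For $V=\emptyset$, Bai and Xu \cite{BX} constructed integral homology classes, and Abouzaid and Bai \cite{AB} constructed complex bordism classes by resolving the universal zero locus of Fukaya and Ono. We use that idea. The constructions of \cite{BX} and \cite{AB} start from a smooth derived orbifold. What is new here, to our knowledge, is the existence of relative invariants in complex bordism and connective K-theory, even for smooth $V$. The construction also works directly over a singular base, without smoothing theory or stratified transversality. We do not prove comparisons with \cite{P1}, \cite{P2}, \cite{BX} or \cite{AB}, and none is used.

\section{Normal crossing divisors and adapted structures}\label{s1}

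Throughout, $X$ is closed of dimension $2m$. A {\em normal crossing divisor} in $(X,\omega)$ is the image $V$ of a codimension two immersion $\iota:\wt V\to X$ of a closed manifold, such that the local branches of $V$ meet transversely and some $\omega$-tame $J$ preserves their tangent spaces. This includes the divisors of \cite[Definition 1.3]{I}. We impose no condition on the 1-jet of $J$. A {\em deformation} is a smooth path $(V_t,\omega_t,J_t)$ of such data. The divisor is {\em simple} if each component of $\wt V$ is embedded.

The normal bundle $N\to\wt V$ is a complex line bundle. Extend $\iota$ to an immersion of a neighborhood of the zero section of $N$, inducing the identity on normal bundles. Let $\sigma$ be the tautological section of the pullback of $N$ to this neighborhood.

\begin{defn} An {\em adapted structure} consists of $J$ and $\iota$ as above, and a complex connection $\nabla$ on the pullback of $N$, such that $\nabla\sigma$ is complex linear with respect to $\iota^*J$ near $\wt V$.
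\end{defn}

\begin{lemma}\label{L.adapted} Every normal crossing divisor has an adapted structure. Adapted structures at the two ends of a deformation can be joined by a path of adapted structures.
\end{lemma}
\begin{proof} Start with any $J,\iota,\nabla$. Let $I$ be the set of branches through a point $x_0\in X$. On a small neighborhood $O$ of $x_0$ that meets no other branch, a local inverse of $\iota$ gives for each $i\in I$ a line bundle $\cL_i$ with a connection and a section $\sigma_i$. By transversality, $\Phi=(\nabla\sigma_i)_{i\in I}:TO\to\bigoplus\cL_i$ has a right inverse $R$. Put
\[
J_O=J+R(\sqrt{-1}\,\Phi-\Phi J).
\]
Then $\Phi J_O=\sqrt{-1}\,\Phi$. Since $\Phi$ is complex linear at $x_0$, we can make $J_O$ as close to $J$ as we wish by shrinking $O$. Patching the $J_O$ by a partition of unity gives an endomorphism $J'$ close to $J$ with $\nabla\sigma\circ J'=\sqrt{-1}\,\nabla\sigma$ near $\wt V$. The same identity holds for $J'(-J'^2)^{-1/2}$. This is an almost complex structure $C^0$-close to $J$, so it is tame.

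For the second statement, two $\omega$-tame structures $J_0,J_1$ are joined by the tame path $J_0(1+tS)(1-tS)^{-1}$, where $S=(J_1+J_0)^{-1}(J_1-J_0)$; see \cite[Chapter II]{AL}. This path preserves every subspace preserved by both $J_0$ and $J_1$. So we may assume that the deformation begins and ends at the given adapted almost complex structures. Interpolate the choices of $\iota$ and $\nabla$, and run the construction above with $t$ as a parameter. For small enough sets $O$ it does not change a structure that is already adapted.
\end{proof}

Fix an adapted structure. Over a set $O$ as in the proof, let $\wt O$ be the product of the frame bundles of the $\cL_i$. The connections make $\wt O$ almost complex, and the sections define a $(\cx^*)^I$-equivariant pseudoholomorphic submersion
\begin{equation}\label{subm}
\sigma:\wt O\longrightarrow\cx^I .
\end{equation}
The bundles $\ker d\sigma$ descend and patch to the {\em logarithmic tangent bundle} $T_X(-\log V)$, whose first Chern class is $c_1(TX)-[V]$. Since $d\sigma$ kills the Nijenhuis tensor of $\wt O$, the Nijenhuis tensor of $J$ along a branch takes values tangent to that branch. This is the 1-jet condition of \cite{I}, so an adapted $J$ is $V$-compatible in her sense.

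If $V=V_1\cup\dots\cup V_k$ is simple, extend each $\cL_i$ over $X$ using the trivialization $\sigma_i$, and patch $\nabla$ with the connection that makes $\sigma_i$ parallel. This gives global {\em defining sections} $(\cL_i,\sigma_i)$: the section $\sigma_i$ cuts out $V_i$ transversely, and $\nabla\sigma_i$ is complex linear everywhere. In general we obtain defining sections on a blowup.

\begin{lemma}\label{L.blowup} An adapted structure determines a closed almost complex manifold $\wh X$, tamed by a symplectic form, and a pseudoholomorphic map $\varpi:\wh X\to X$ which is an isomorphism over $X\setminus V$. The preimage of $V$ is a simple divisor $\wh V=\wh V_1\cup\dots\cup\wh V_m$ with defining sections. Near each point of $\wh X$, the branches of $V$ through its image can be numbered so that
\begin{equation}\label{monomial}
\varpi^*(\cL_i,\sigma_i)\cong\bigotimes_{j\ge i}(\wh\cL_j,\wh\sigma_j).
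\end{equation}
The logarithmic tangent bundle of $\wh X$ is pulled back from $X$, and pseudoholomorphic maps with smooth domain and no component in $V$ lift uniquely. All of this varies smoothly in families.
\end{lemma}
\begin{proof} Let $\wh\cx^I$ be the blowup of $\cx^I$ along the product of the ideals of all proper coordinate subspaces. It is the smooth toric variety of the barycentric subdivision. It has one chart for each ordering of $I$, with coordinates $w_j$ such that $z_i=\prod_{j\ge i}w_j$. Put
\[
\wh O=(\wt O\times_{\cx^I}\wh\cx^I)/(\cx^*)^I .
\]
This is an almost complex manifold, because \eqref{subm} is a pseudoholomorphic submersion. Over $\{z_i\ne0\}$ the blowup is $\cx^*\times\wh\cx^{I\setminus i}$, so the $\wh O$ patch to a manifold $\wh X$. The divisors $\{w_j=0\}$, with their line bundles and sections, patch to $\wh V_j$ and $(\wh\cL_j,\wh\sigma_j)$. Everything except tameness follows from the fiber product description.

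Locally $\wh X$ lies in the fiber product of the bundles $\PP(\bigoplus_{i\in I'}\cL_i)$, for $\emptyset\ne I'\subseteq I$. The product of their hyperplane bundles is the global line bundle $\bigotimes_j\wh\cL_j^{\,1-2^j}$. So this bundle has local connections whose Chern forms are positive on complex lines in $\ker d\varpi$. Patch them by a partition of unity pulled back from $X$. The derivatives of the cutoff functions vanish on $\ker d\varpi$, so the resulting Chern form $\theta$ is still positive there. By compactness $\varpi^*\omega+\varepsilon\theta$ tames $\wh X$ for small $\varepsilon>0$.
\end{proof}

\section{Outline of the construction}\label{s2}

\subsection{Brief review of the tools} A {\em rel-smooth manifold} over a space $Z$ is a Hausdorff space $T\to Z$ locally isomorphic to open subsets of $Z\times\R^a$, with transition maps whose derivatives of all orders in the $\R^a$ direction exist and are jointly continuous. Rel-smooth maps are defined in the same way, and $T^v$ denotes the vertical tangent bundle. We use the gluing theorem in the following form.

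\begin{theorem}[{\cite[Theorems 3.5 and 3.6]{Sw}, see \cite[\S2.2]{HS}}]\label{T.glue} Consider a holomorphic family of nodal curves over a complex manifold $B$, and an almost complex manifold $Q$. The space $\Hol(Q)$ of pseudoholomorphic maps from the fibers to $Q$ whose linearized operator is onto is a rel-smooth manifold over $B$. It represents the functor of rel-smooth families of such maps, and its vertical tangent spaces are the kernels of the linearized operators.
\end{theorem}

We also use {\em linear gluing}. Along a Gromov continuous family of pseudoholomorphic maps, consider real Cauchy--Riemann operators induced by fixed data on the target, augmented by finitely many inhomogeneous terms. Then surjectivity is an open condition, and where it holds the kernels form a vector bundle; see \cite[Appendix B]{Pa1}, \cite[\S6]{AMS1} and \cite[\S2.2]{HS}.

\begin{theorem}[{Hironaka, in the form \cite[Theorem 3.36]{Ko}}]\label{T.res} One can assign to each reduced complex algebraic variety $K$ a projective birational morphism $\wt K\to K$, with $\wt K$ smooth, in a way that commutes with pullback by smooth morphisms.
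\end{theorem}

We fix one such assignment. For a compact subset $M$ of a Euclidean neighborhood retract, $\check{MU}_*(M)$ denotes the inverse limit of the complex bordism groups of its neighborhoods. This \v Cech group depends only on $M$ and is functorial. For a finite complex it is the ordinary bordism group. We define $\check H_*(M;\Z)$ and $\check H_*(M;\Q)$ similarly; the latter is dual to \v Cech cohomology.

\subsection{Charts over a variety} From now on $G$ is a product of complex general linear groups, $G_0\subset G$ is the product of the unitary groups, and $H=G/G_0$ is the corresponding space of Hermitian metrics. Representations of $G$ are algebraic and finite dimensional.

\begin{defn}\label{D.chart} Let $Z$ be a normal quasiprojective $G$-variety of pure dimension. A {\em chart over $Z$} consists of
\begin{enumerate}[(i)]
\item a rel-smooth manifold $T\to Z$ with a proper rel-smooth $G$-action that covers the action on $Z$ and has finite stabilizers;
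\item an equivariant real vector bundle $F_T$ with a continuous invariant section $\psi$, such that $M=\psi^{-1}(0)/G$ is compact;
\item a stable complex structure on $T^v-F_T$ along $\psi^{-1}(0)$.
\end{enumerate}
The last item is an equivariant isomorphism $T^v\oplus A_1\cong F_T\oplus A_2$ with $A_1,A_2$ complex, up to homotopy and adding complex bundles. The {\em dimension} of the chart is $2\dim_\cx Z-2\dim_\cx G+\operatorname{rk}T^v-\operatorname{rk}F_T$.
\end{defn}

We freely shrink $T$ around the zero set. There are three ways of passing from one chart to another, each of which transports the stable complex structure.
\begin{enumerate}
\item[(M1)] {\em Homotopy.} Take the two ends of a chart over $Z\times[0,1]$.
\item[(M2)] {\em Reduction.} Suppose $F_T=F'\oplus F''$ and $\psi=(\psi',\psi'')$, where $\psi''$ is rel-smooth and fiberwise transverse to zero. Pass to $((\psi'')^{-1}(0),F',\psi')$.
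\item[(M3)] {\em Change of base.} Suppose $G=G_1\times G_2$, and $Z\to Z_1$ is a smooth equivariant morphism with $G_2$ acting trivially on $Z_1$. Suppose $T\to Z$ is a submersion of rel-smooth manifolds over $Z_1$, and $T\to T/G_2$ is a rel-smooth principal bundle over $Z_1$. Pass to the chart $T/G_2$ over $Z_1$.
\end{enumerate}
Sections \ref{s3} and \ref{s4} give the moduli space a chart, unique up to these moves. Sections \ref{s5} and \ref{s6} attach to every chart a class in $\check{MU}_*(M)$.

\section{The relative moduli space}\label{s3}

Until \S\ref{S.general} we assume that $V=V_1\cup\dots\cup V_k$ is simple, with defining sections $(\cL_i,\sigma_i)$. The sequence $s$ assigns multiplicities $s_i(x)\ge0$ to each marked point $x$, with $\sum_xs_i(x)=A\cdot V_i$. Let $I(x)=\{i\mid s_i(x)>0\}$. In \cite{I} the set $I(x)$ is abstract, and one takes the disjoint union over its injections into $\{1,\dots,k\}$. The target of $\Ev$ is
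\[
\PP_s(NV)=\prod_x\PP_{s(x)}(NV_{I(x)}).
\]
The factor for $x$ is the projectivization, with weights $s(x)$, of the normal bundle of $V_{I(x)}=\bigcap_{i\in I(x)}V_i$; it is $X$ if $I(x)=\emptyset$. Domains may be disconnected, and $\chi$ is the Euler characteristic of their smoothing. We take $\oM_{\chi,\ell}$ to be the disjoint union of the coarse Deligne--Mumford spaces of the possible topological types, an unstable connected component contributing a point.

\subsection{The base} Choose a line bundle $\cL_0$ on $X$ with a connection whose Chern form tames $J$. After replacing it by a power, $|\deg f^*\cL_i|\le\deg f^*\cL_0$ for every curve $f$ that is holomorphic for $J$ or for a nearby structure.

Consider marked nodal curves $C$ with line bundles $L_0,\dots,L_k$ of total degrees $c_1(\cL_i)A$. We require that $|\deg L_i|\le\deg L_0$ on every component and that $\mathcal A=\omega_C(\sum x)\otimes L_0^3$ be ample. These objects form a smooth algebraic stack of finite type. For large $n$ the bundles $\mathcal A^n$ and $\mathcal A^n\otimes L_i$ are very ample and have no first cohomology. Choosing bases of their $k+2$ spaces of sections presents the stack as $[B/G]$. The variety $B$ is smooth. It is quasiprojective, being affine over a locally closed subscheme of a Hilbert scheme of marked curves. The universal curve $\cC\to B$ has smooth total space.

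Let $B^+\to B$ be the affine morphism that parametrizes sections $\eta_i\in H^0(C,L_i)$ for $1\le i\le k$. Let $Z^\circ\subset B^+$ be the locus where
\[
C\text{ is smooth}\qquad\text{and}\qquad \operatorname{div}\eta_i=\sum_xs_i(x)\,x\quad\text{for all }i .
\]
On $Z^\circ$ the pairs $(L_i,\eta_i)$ are determined by the marked curve, and only $L_0$ is free. So $Z^\circ$ is smooth, and
\begin{equation}\label{dimZ}
\dim_\cx Z^\circ-\dim_\cx G=(\ell-3\chi/2)-\chi/2=\ell-2\chi .
\end{equation}
The leading coefficient of $\eta_i$ at $x$ is a nonzero element of $L_i|_x\otimes(T_x^*C)^{s_i(x)}$. These coefficients define a section over $Z^\circ$ of the bundle with fiber
\begin{equation}\label{wproj}
\prod_{x}\PP_{s(x)}\Big(\bigoplus_{i\in I(x)}L_i|_x\Big),
\end{equation}
where the factor for $x$ is a point if $I(x)=\emptyset$. We define $Z$ to be the normalization of the closure of its graph. It is a normal quasiprojective $G$-variety, proper over $B^+$, and $Z^\circ$ is dense in it.

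\subsection{Maps over the base} Let $W\to\cC\times X$ be the torus bundle whose fiber at $(c,y)$ consists of isomorphisms $\varphi_i:\cL_i|_y\to L_i|_c$ for $0\le i\le k$. The connections give $W$ a $G$-invariant almost complex structure $J_W$. Let $\mathbf L\to\cC$ be the total space of $L_1\oplus\dots\oplus L_k$. By \eqref{subm},
\[
q:W\longrightarrow\mathbf L,\qquad q(c,y,\varphi)=\big(\varphi_i\sigma_i(y)\big)_{i\ge1}
\]
is a pseudoholomorphic submersion. The bundle $\cV=\ker dq$ is the pullback of $T_X(-\log V)\oplus\cx$.

A point $z\in Z$ determines a curve $C_z$ and a holomorphic map $\eta_z:C_z\to\mathbf L$. A pseudoholomorphic lift $w:C_z\to W$ of $\eta_z$ is the same thing as a $J$-holomorphic map $f:C_z\to X$ together with holomorphic isomorphisms $f^*\cL_i\cong L_i$ that send $f^*\sigma_i$ to $\eta_i$. Let $P$ be the space of pairs $(z,w)$ with $f_*[C_z]=A$, with the topology of uniform convergence.

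\begin{defn} The relative moduli space is $\oM_{A,\chi,s}(X,V)=P/G$. The automorphism group of a point is its stabilizer in $G$.
\end{defn}

The part over $Z^\circ$ consists of the maps with smooth domain, no component in $V$, and contact $s$. This is the top stratum in \cite{I}, although our compactification is not the one by buildings. On all of $Z$ we have $\eta_i(x)=0$ for $i\in I(x)$. So $f(x)\in V_{I(x)}$, and $\varphi_i$ identifies $L_i|_x$ with the normal line of $V_i$. The point of \eqref{wproj} given by $z$ therefore extends $\Ev$ continuously.

\begin{lemma}\label{L.compact} The action of $G$ on $P$ is proper with finite stabilizers, and $P/G$ is compact.
\end{lemma}
\begin{proof} The map $f$ is stable because $\mathcal A$ is ample. Conversely, a stable map of class $A$ together with a choice of the $k+2$ bases gives a point of $B^+$ and a lift $w$. By linear gluing, the $k+2$ spaces of sections form vector bundles over the compact orbispace of stable maps. So the analogue of $P$ with $Z$ replaced by $B^+$ is the product of their frame bundles, and the lemma holds for it. The space $P$ is its base change under the proper map $Z\to B^+$.
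\end{proof}

\section{Thickening the moduli space}\label{s4}

\subsection{Construction of a chart} For $(z,w)\in P$, let $D_w$ be the linearized Cauchy--Riemann operator on $w^*\cV$. Let $D_w^t$, $0\le t\le1$, be the segment from $D_w$ to its complex linear part. By Lemma \ref{L.compact}, averaging Hermitian metrics gives an equivariant map $\mu:P\to H$. The preimage $P_0$ of the base point is a compact $G_0$-space.

A {\em perturbation} is a representation $E$ of $G$ and a smooth equivariant family
\[
\nu_{h,e}\in C^\infty\big(W,\ov{\mathrm{Hom}}(T\cC,\cV)\big),\qquad h\in H,\ e\in E,
\]
which is complex linear in $e$. Here $\ov{\mathrm{Hom}}$ denotes antilinear maps. Such a family is determined by a $G_0$-equivariant linear map at the base point of $H$. We call it {\em sufficient} if
\begin{equation}\label{onto}
(\xi,e)\longmapsto D^t_w\xi+w^*\nu_{h,e}
\end{equation}
is onto for all $(z,w)\in P$ and all $t$, with $h=\mu(z,w)$.

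Sufficient perturbations exist. At a point of $P_0\times[0,1]$, the cokernel of $D_w^t$ is spanned by forms supported away from the nodes. These extend to $W$, because $w$ is an embedding. By the Peter--Weyl theorem the extensions can be approximated by sections lying in a finite dimensional $G_0$-representation. Surjectivity is open and $P_0\times[0,1]$ is compact, so finitely many of these representations suffice.

Let $T$ be the space of tuples $(z,h,e,w)$ such that $w$ is a lift of $\eta_z$ in class $A$ which solves
\begin{equation}\label{CR}
\ov\partial w+w^*\nu_{h,e}=0,
\end{equation}
and such that the linearization of \eqref{CR} in $(w,e)$ is onto. Equation \eqref{CR} says that $w$ is holomorphic for the almost complex structure $J_W+2J_W\nu_{h,e}$. The map $q$ is still pseudoholomorphic for this structure.

\begin{lemma}\label{L.submersion} The space $T$ is a rel-smooth manifold over $Z$, and $T^v$ is the kernel of the linearization of \eqref{CR}. If the curves are pulled back under a smooth morphism $Z\to Z_1$, then $T\to Z$ is a submersion of rel-smooth manifolds over $Z_1$.
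\end{lemma}
\begin{proof} The statement is local. Regard the parameters $(h,e)$ as real points of an open set $\Omega\subset\cx^a$, and extend the family of almost complex structures constantly in the imaginary directions. Then $W\times\Omega\to\mathbf L\times\Omega$ is a pseudoholomorphic submersion.

After shrinking $B$, embed $\cC$ in $B\times\PP^r$ so that $H^1(\cO(1))=0$ on the fibers and each $L_i$ is a subbundle of a sum of copies of $\cO(1)$. The trivial bundle is also such a subbundle. Using coordinates on $B\times\Omega$, we obtain a holomorphic embedding of $\mathbf L\times\Omega$ in the total space of a sum of copies of $\cO(1)$ over $\PP^r$. Let $Q$ be a tubular neighborhood of the image. Along the curves $\eta_z$, the bundle $TQ$ is an extension of quotients of sums of $\cO(1)$, so $H^1(TQ)=0$. We thus have a rel-smooth map
\begin{equation}\label{toHol}
Z\times H\times E\longrightarrow\Hol(Q).
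\end{equation}

Pull back $W\times\Omega$ to a submersion $W_Q\to Q$, together with a complex complement of $\cV$, which becomes a horizontal distribution. The complex structures of $\cV$ and of $Q$ then define an almost complex structure on $W_Q$. It extends the given one, and the projection to $Q$ is pseudoholomorphic. Write $D_Q$ for the linearized operator of $w$ as a map to $W_Q$. There is an exact sequence
\[
\ker D_Q\to H^0(TQ)\to\operatorname{coker}D_w\to\operatorname{coker}D_Q\to0 .
\]
By the definition of $T$, the composition $E\to H^0(TQ)\to\operatorname{coker}D_w$ is onto. Hence $D_Q$ is onto, and $\Hol(W_Q)\to\Hol(Q)$ is fiberwise transverse to \eqref{toHol}. Their fiber product is $T$, so Theorem \ref{T.glue}, applied to each connected component of the curves, gives the first statement. The second follows in the same way, since \eqref{toHol} is also rel-smooth over $Z_1$. The universal property in Theorem \ref{T.glue} shows that these structures are independent of $Q$ and preserved by $G$.
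\end{proof}

The action on $T$ is proper because $T$ maps to $H$. Extend $\mu$ from the closed set $\{e=0\}$ to an equivariant continuous map $T\to H$, and put
\begin{equation}\label{chart}
F_T=E\oplus TH,\qquad \psi=\big(e,\ -\exp_h^{-1}\mu\big).
\end{equation}
The zero set of $\psi$ is $P$. Along it, $T^v$ is the sum of $TH$ and the kernel of \eqref{onto} at $t=0$. By linear gluing these kernels form a bundle over $P\times[0,1]$, which is complex at $t=1$. This defines a stable complex structure on $T^v-F_T$. So \eqref{chart} is a chart. The index of $D_w$ is
\[
2c_1(TX)A-2A\cdot V+(m+1)\chi ,
\]
and with \eqref{dimZ} this shows that the dimension of the chart is \eqref{dim}. The map $\st\times\Ev$ is defined on all of $T$.

\begin{prop}\label{P.unique} For fixed $J$ and defining sections, any two of these charts are related by moves {\rm (M1)--(M3)} that do not change the moduli space. A sufficiently short smooth path of $J$'s and defining sections gives a chart over $Z\times[0,1]$.
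\end{prop}
\begin{proof} Two sufficient perturbations $E_1,E_2$ give charts that are reductions of the chart of $E_1\oplus E_2$. Two choices of $\mu$ are joined by a segment of Hermitian metrics. By compactness one perturbation is sufficient along the whole segment, which gives a homotopy. Along a short path of $J$'s we may keep $\cL_0$ fixed, and the construction applies with the path parameter included among the real parameters in Lemma \ref{L.submersion}.

It remains to compare two choices of $(\cL_0,n)$, with data $(G_1,Z_1,W_1)$ and $(G_2,Z_2,W_2)$. Repeat the construction with both auxiliary line bundles and both collections of bases. This gives a variety $Z$ with an action of $G_1\times G_2$. The forgetful map $Z\to Z_1$ is smooth, since it forgets a line bundle and some bases, and since closure and normalization commute with smooth base change. By symmetry it suffices to compare $Z$ with $Z_1$.

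The new bundle $\cV$ is pulled back from a bundle $\cV_1\oplus\cx$ on $W_1$, and the curves already embed in $W_1$. So there is a sufficient perturbation which is pulled back from $W_1$. It is independent of the second factor $H_2$ of $H$, and $G_2$ acts trivially on it. Its $\cV_1$ component is a sufficient perturbation for $Z_1$, with solution space $T_1$. The solution space over $Z$ has the form $T'\times H_2$.

At a point of $T_1$, the $\cx$ component of the perturbation modifies the $\ov\partial$-operator on the pullback of the second auxiliary bundle. A lift of this point to $T'$ amounts to a choice of the second collection of bases for the modified holomorphic structure. Thus the fibers of $T'\to T_1$ are free $G_2$-orbits. By Lemma \ref{L.submersion} this map is rel-smooth over $Z_1$. The linearization of the same description shows that the kernel of its vertical differential is the Lie algebra $\mathfrak g_2$. By counting dimensions it is a submersion, hence a principal bundle near the zero set.

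By averaging, we can now take the second component $\mu_2$ of $\mu$ to be a rel-smooth function on $T'$. The equation $h_2=\mu_2$ is then transverse, and (M2) removes the factor $H_2$. Move (M3) turns the resulting chart into $T_1$. The vertical tangent bundles are related by the exact sequences
\[
0\to T^v_{T'/Z}\to T^v_{T'/Z_1}\to T_{Z/Z_1}\to0,\qquad
0\to\mathfrak g_2\to T^v_{T'/Z_1}\to T^v_{T_1/Z_1}\to0 .
\]
These are induced by complex linear maps that intertwine the linearized operators. They therefore persist for all $t$ in \eqref{onto}, and the stable complex structures agree.
\end{proof}

\subsection{Divisors that are not simple}\label{S.general} Now $V_{I(x)}$ is the manifold of points of $X$ equipped with an injection of $I(x)$ into the set of branches through them, as in \cite[\S A.1]{I}. List the multiplicities at $x$ as $s_1\ge\dots\ge s_r>0$, put $s_j=0$ for $j>r$, and set $\wh s_j=s_j-s_{j+1}$. By \eqref{monomial}, maps with contact $s$ lift to maps into $(\wh X,\wh V)$ with contact $\wh s$. We apply the construction above to $(\wh X,\wh V,\wh s)$, for all classes over $A$ with the required intersection numbers. These classes have the same area, so only finitely many occur. We make two changes.

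First, in \eqref{wproj} we use $\PP_{s(x)}\big(\bigoplus_{i\le r}\bigotimes_{j\ge i}L_j|_x\big)$, with the section given by the corresponding products of leading coefficients. Second, a point of $\bigcap_{\wh s_j>0}\wh V_j$ determines $r$ branches of $V$ through its image, each with a multiplicity. We replace $P$ and $T$ by the finite coverings on which these branches are identified with $I(x)$, respecting multiplicities.

Formula \eqref{monomial} then defines $\Ev$ continuously near each point of $T$. The local definitions agree over $Z^\circ$, where they are the leading coefficients of the map to $X$. This part of $T$ is dense, so they patch. The proofs of Lemma \ref{L.compact} and Proposition \ref{P.unique} are unchanged.

\section{Euler classes on singular quotients}\label{s5}

Call a reduced $G$-variety $Y$ {\em stable} if its stabilizers are finite and it has a geometric quotient $\pi:Y\to\ov Y$, with $\pi$ affine and $\ov Y$ quasiprojective. The action is then proper. The basic example is the set $U^{\rm s}$ of points with closed orbit and finite stabilizer in an affine $G$-variety $U$. Stability passes to invariant locally closed subvarieties, to varieties affine over $Y$, and to products with normal quasiprojective $G$-varieties \cite{MFK}.

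A {\em triple} $(Y,F,\psi)$ consists of a stable variety of pure dimension, an equivariant algebraic vector bundle $F$, and a continuous invariant section $\psi$. The section is defined over a subset $O\subset\ov Y$ which is open in the classical topology, and its zero set $M\subset O$ is compact. We shrink $O$ so that its closure is compact and $\psi$ is defined and nonzero on $\partial O$. We also fix an invariant metric on $F$.

\subsection{Definition of the class} Let $\ov F=(\pi_*F)^G$. This coherent sheaf is locally free over the open set $\ov Y{}^*$ of free orbits. Choose an algebraic vector bundle $\La$ on $\ov Y$ and a surjection $\La\to\ov F$. Define
\begin{equation}\label{K}
K=K(Y,F,\La)=\text{the closure in $\La$ of }\ \ker\big(\La\to\ov F\big)\big|_{\ov Y{}^*}.
\end{equation}
For $y\in Y$ there is an evaluation map $\ev:\La_{\pi(y)}\to F_y$. It vanishes on $K$ by continuity. Because taking invariants is exact, its image is the subspace fixed by the stabilizer of $y$.

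In particular, each value of $\psi$ is in the image of $\ev$. Using a partition of unity, we can therefore approximate $\psi$ uniformly by $\ev\,\la$, where $\la$ is a continuous section of $\La$. Choose $\la$ so that
\begin{equation}\label{approx}
|\ev\,\la-\psi|<|\psi|\quad\text{on }\partial O .
\end{equation}
On the resolution $\wt K$ the pullback of $\La$ has a tautological section $\kappa$. At a zero of $\kappa-\la$ we have $\ev\,\la=0$, so there are no zeros over $\partial O$. Since $\wt K\to\La$ is proper, the zero set in $\wt K|_O$ is compact. Perturb $\kappa-\la$ to a smooth transverse section. Its zero set is a closed manifold with stable tangent bundle $T\wt K-\La$, so it defines a class in $MU_*(O)$ of dimension $2(\dim_\cx\ov Y-\operatorname{rk}_\cx F)$.

\begin{lemma}\label{L.Euler} This class is independent of $\la$ and $\La$. As $O$ shrinks it defines
\[
e(Y,F,\psi)\in\check{MU}_*(M).
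\]
If $\psi_t$ is a homotopy with compact total zero set, the classes of its two ends have the same image in the bordism of that set.
\end{lemma}
\begin{proof} Condition \eqref{approx} is convex, and a path of sections $\la$ gives a bordism in $\wt K\times[0,1]$. The same argument applies to a homotopy of $\psi$. A fine enough approximation works for two given neighborhoods at once, so the classes are compatible as $O$ shrinks.

It remains to compare $\La$ with $\La\oplus\La_1$, for any map $\La_1\to\ov F$. Zariski locally this map lifts to $\La$. The resulting shear preserves the $\La_1$ coordinate and identifies $K(Y,F,\La\oplus\La_1)$ with $K\times_{\ov Y}\La_1$. By Theorem \ref{T.res} the same holds for the resolutions. So the $\La_1$ component $\kappa_1$ of the tautological section is holomorphic and transverse to zero, with zero set $\wt K$. Computing with the section $(\la,0)$ gives the same class.
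\end{proof}

\begin{lemma}\label{L.canonical}
{\rm (a)} The images of $e(Y,F,\psi)$ in connective K-homology and in integral homology are independent of the resolution.

{\rm (b)} Let $[M]^{\rm vir}\in\check H_*(M;\Q)$ be the cap product of the fundamental class of the stack $[Y/G]$ with the pullback under $\psi$ of the Thom class of $F$. Its difference with the image of $e(Y,F,\psi)$ comes from $\check H_*(M\setminus\ov Y{}^*;\Q)$.
\end{lemma}
\begin{proof} (a) Two resolutions are dominated by a third, so consider a projective birational morphism $g:K_1\to K_2$ of smooth varieties. Since $Rg_*\cO=\cO$, the Riemann--Roch theorem of \cite{BFM} gives $g_!1=1$ in topological $K^0(K_2)$. This group equals $ku^0(K_2)$. The projection formula now proves the claim for $ku$, and the claim for integral homology follows.

(b) Both classes can be computed on the compact zero set of $\ev\,\la$. Over $\ov Y{}^*$, the variety $K$ is a subbundle of $\La$ with quotient $\ov F$. So the two classes have the same restriction to the Borel--Moore homology of the part of this zero set in $\ov Y{}^*$. Their difference therefore comes from $O\setminus\ov Y{}^*$. A \v Cech cohomology class of $M$ that vanishes on $M\setminus\ov Y{}^*$ vanishes on $O\setminus\ov Y{}^*$ for small $O$, and so it pairs trivially with the difference. This is the dual form of the assertion.
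\end{proof}

\subsection{Stabilization} Let $p:Y'\to Y$ be a smooth equivariant morphism of stable varieties, with relative tangent bundle $T_p$. Let $j$ be a {\em continuous} equivariant section of $p$ over $O$. Let $\tau$ be an invariant section of $T_p$ near the image of $j$, rel-smooth over $Y$, which vanishes exactly on that image and has the identity as vertical derivative there. We call
\[
\big(Y',\ p^*F\oplus T_p,\ (p^*\psi,\tau)\big)
\]
a {\em stabilization} of $(Y,F,\psi)$. It has the same zero set $M$.

\begin{prop}\label{P.stab} Stabilization does not change $e(Y,F,\psi)$.
\end{prop}
\begin{proof} \noindent{\bf Step 0. Reduction to affine morphisms.} By Jouanolou's lemma \cite{Jo}, there is an affine variety which is a vector bundle torsor over $\ov Y{}'$. Its pullback $Y''\to Y'$ is an affine variety and has a continuous equivariant section. Both $Y''\to Y'$ and $Y''\to Y$ are smooth and affine. The exact sequence of their relative tangent bundles splits equivariantly on $Y''$. So stabilizing first to $Y'$ and then to $Y''$ is a stabilization from $Y$ to $Y''$. We may therefore assume that $p$ is affine.

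\smallskip\noindent{\bf Step 1. Making $\tau$ fiberwise algebraic.} Since $p$ is affine, there is an equivariant algebraic bundle $\mathcal B$ on $Y$ and a map $p^*\mathcal B\to T_p$ such that $\mathcal B_y$ surjects onto the 1-jets of vector fields at each point of $p^{-1}(y)$. Choose a continuous invariant section $b$ of $\mathcal B$ such that $b(y)$ has the same 1-jet as $\tau$ at $j(y)$. After a linear homotopy, we may assume that $\tau$ equals $b(y)$ on each fiber.

Fix a thin invariant tube around the image of $j$. By the implicit function theorem, every invariant section of $\mathcal B$ close enough to $b$ gives a vector field with exactly one zero in each fiber of the tube. This zero is nondegenerate. By uniqueness, it has the same stabilizer as its image in $Y$.

\smallskip\noindent{\bf Step 2. Choosing generators.} Let $\La,\la$ compute $e(Y,F,\psi)$, with $\ev\,\la$ close to $\psi$. The map $\ov Y{}'\to\ov Y$ is affine. So there are bundles $\La_1,\La_2$ on $\ov Y$ such that the pullbacks of $\La\oplus\La_1$ and of $\La_2$ surject onto $\ov{p^*F}$ and onto $\ov{T_p}$. We include in $\La_2$ a summand that surjects onto $\ov{\mathcal B}$, and take a section $\la_2$ of this summand with $\ev\,\la_2$ close to $b$. Let
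\[
K'=K(Y',\ p^*F\oplus T_p,\ \La\oplus\La_1\oplus\La_2).
\]
The class of the stabilization is defined on $\wt K'$, over the tube, by the equations
\begin{equation}\label{three}
\kappa=\la,\qquad\kappa_1=0,\qquad\kappa_2=\la_2 .
\end{equation}

\smallskip\noindent{\bf Step 3. Solving the last two equations.} An element $\kappa_2$ of $\La_2$ over $\pi(y)$ defines a vector field on $p^{-1}(y)$. Let $D\subset Y'\times_{\ov Y}\La_2$ consist of the pairs $(y',\kappa_2)$ such that $y'$ is a nondegenerate zero of this vector field and has the same stabilizer as $p(y')$. By Step 1, all solutions of \eqref{three} lie over $D$.

The variety of nondegenerate zeros is \'etale over $Y\times_{\ov Y}\La_2$. Luna's fundamental lemma \cite{Lu} says that an equivariant \'etale map of stable varieties, near an orbit whose stabilizer it preserves, is the pullback of an \'etale map of quotients. Hence $D$ is open in the variety of zeros, the map $\ov D\to\La_2$ is \'etale, and $D=Y\times_{\ov Y}\ov D$. It follows that the sheaf of invariant sections of $F$ on $\ov D$ is the pullback of $\ov F$. So it is generated by $\La$, and
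\[
K(D,F,\La)=K\times_{\ov Y}\ov D .
\]
On the other hand, the open part of $K'$ lying over $\ov D$ equals $K(D,F,\La\oplus\La_1)$. Indeed, both are the closure of the set where $y'$ has trivial stabilizer and both $\kappa+\kappa_1$ and $\kappa_2$ vanish at $y'$.

By the proof of Lemma \ref{L.Euler}, the equation $\kappa_1=0$ cuts out transversely the resolution of $K\times_{\ov Y}\ov D$. Since $\ov D\to\ov Y$ is smooth, this resolution is $\wt K\times_{\ov Y}\ov D$. It is \'etale over the total space of $\La_2\to\wt K$. After smoothing $\la_2$ on $\wt K$, the equation $\kappa_2=\la_2$ cuts out transversely the preimage of the graph of $\la_2$, with normal bundle $\La_2$. By Step 1, inside the tube this preimage is a single copy of $\wt K|_O$. Its stable complex structure is that of $\wt K$. The remaining equation $\kappa=\la$ is the one defining $e(Y,F,\psi)$.
\end{proof}

\begin{cor}\label{C.iso} If $g:F_1\to F_2$ is a continuous equivariant complex linear isomorphism over $O$, then $e(Y,F_1,\psi)=e(Y,F_2,g\psi)$.
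\end{cor}
\begin{proof} Stabilize both triples along the section $g$ of the smooth affine morphism $\mathrm{Isom}(F_1,F_2)\to Y$. There the two bundles are algebraically isomorphic. Under this isomorphism the pullbacks of $\psi$ and $g\psi$ agree on $\{\tau=0\}$. So the two stabilized sections are joined by a linear homotopy with constant zero set.
\end{proof}

\section{Algebraic models of a chart}\label{s6}

Let $(T,F_T,\psi)$ be a chart over $Z$, with zero set $P$ and $M=P/G$.

\begin{defn} A {\em model} of the chart consists of
\begin{enumerate}[(i)]
\item a stable variety $Y$ with a smooth equivariant morphism to $Z$;
\item an equivariant rel-smooth embedding $T\to Y$ over $Z$, with fiberwise normal bundle $N_T$;
\item an equivariant algebraic bundle $F$ on $Y$ and an equivariant real isomorphism $F_T\oplus N_T\cong F|_T$.
\end{enumerate}
We require that the resulting identification $T^v-F_T=T_{Y/Z}-F$ induce the given stable complex structure.
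\end{defn}

The fiberwise exponential map of an invariant metric identifies a neighborhood of $T$ in $Y$ with a neighborhood of the zero section of $N_T$. On it, $\psi$ and the tautological section of $N_T$ define a section $\psi_Y$ of $F$ with zero set $P$. Tubular neighborhoods are unique up to isotopy, so the triple $(Y,F,\psi_Y)$ is determined by the model up to homotopies that keep the zero set fixed.

\begin{lemma}\label{L.model} Every chart has a model.
\end{lemma}
\begin{proof} We first embed $T$, following the proof of the Mostow--Palais theorem. If $\phi$ is a compactly supported rel-smooth map from $T$ to a representation, then $t\mapsto\int_Gg^{-1}\phi(gt)\,dg$ is equivariant and rel-smooth. Near $P$ these averages approximate any continuous equivariant map. At a point $t$ with stabilizer $\Gamma$ their values fill the $\Gamma$-fixed subspace.

The affine variety $G/\Gamma$ is a closed orbit in some representation. So there is an equivariant rel-smooth map $u_0$ such that $u_0(t)$ has closed orbit and stabilizer exactly $\Gamma$. Composing with a smooth equivariant retraction onto this orbit gives a map $\rho$ from a neighborhood of $Gt$ to $G/\Gamma$.

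Next choose $\phi$ whose vertical derivative at $t$ is injective and $\Gamma$-equivariant. This is possible because every representation of $\Gamma$ embeds in one of $G$. After convolving with a narrow bump function on $G$, the function $\phi(gt')$ is also smooth in $g$. Then
\[
u_1(t')=\sum_{g\in\rho(t')}g\,\phi(g^{-1}t')
\]
is equivariant and rel-smooth, and we extend it by an invariant cutoff function. On $\ker du_0\subset T^v_t$ we have $d\rho=0$, so there $du_1$ is close to $|\Gamma|\,d\phi$. Thus $(u_0,u_1)$ is a fiberwise immersion at $t$, and it is injective on $Gt$. Different orbits are separated by invariant functions.

A point in a sum of representations has closed orbit and finite stabilizer as soon as one of its components does. Since $M$ is compact, finitely many of the maps above therefore embed a neighborhood of $P$ in $Y=Z\times U^{\rm s}$, for a representation $U$.

It remains to make $F_T\oplus N_T$ algebraic. We have $P=G\times_{G_0}P_0$ with $P_0$ compact, so every equivariant complex bundle over $P$ is a summand of a representation. Adding $N_T$ to the isomorphism in Definition \ref{D.chart} gives
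\[
TU\oplus A_1\cong F_T\oplus N_T\oplus A_2 .
\]
Choose a representation $U'$ that has $A_2$ as a summand. Replace $U$ by $U\times U'$, mapping $T$ to $0\in U'$. Now $F_T\oplus N_T$ is a complex bundle near $P$. Write it as the image of an equivariant rel-smooth family of idempotents in a representation. Let $\Pi$ be the smooth affine variety of idempotents of this rank. Replace $U$ by $U\times\Pi$, mapping $T$ to $\Pi$ by this family. Then $F_T\oplus N_T$ becomes the restriction of the sum of $T\Pi$ and the tautological bundle of $\Pi$.
\end{proof}

\begin{theorem}\label{T.class} The class $[M]_{MU}=e(Y,F,\psi_Y)\in\check{MU}_*(M)$ is independent of the model, and its dimension is that of the chart. It is unchanged by {\rm (M2)} and {\rm (M3)}. Under {\rm (M1)}, the classes of the two ends have the same image in the bordism of the total zero set.
\end{theorem}
\begin{proof} The dimension follows from $T^v-F_T=T_{Y/Z}-F$. Given two models, embed $T$ diagonally in $Y=Y_1\times_ZY_2$. Using the tubular retraction, the map $T\to Y_2$ extends to a continuous section of $Y\to Y_1$ near $T$. Stabilizing the first triple along this section gives the triple of a model on $Y$ with bundle $F_1\oplus T_{Y_2/Z}$. In the same way the second triple stabilizes to the triple of a model on $Y$ with bundle $F_2\oplus T_{Y_1/Z}$.

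Along $T$, both bundles are identified with the sum of $F_T$ and the normal bundle of $T$ in $Y$. They induce the same stable complex structure on it. So after adding a complex bundle, which we may take to be a representation $U'$, the real isomorphism between them is homotopic to a complex linear one. Adding $U'$ is the stabilization from $Y$ to $Y\times U'$. The two classes are therefore equal by Proposition \ref{P.stab}, Lemma \ref{L.Euler} and Corollary \ref{C.iso}.

For (M1), the proof of Lemma \ref{L.model} embeds the whole family in $Y\times[0,1]$. This gives a homotopy of sections, and Lemma \ref{L.Euler} applies.

For (M2), let $T'=(\psi'')^{-1}(0)$. Its normal bundle in $T$ is $F''$, so a model of $T$ is also a model of $T'$. Choose a tubular neighborhood of $T'$ in $T$ on which $\psi''$ is the tautological section. On it, $\psi'$ is linearly homotopic to the pullback of $\psi'|_{T'}$. Hence the two triples are homotopic, with constant zero set.

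For (M3), run the proof of Lemma \ref{L.model} with all maps to $U$ chosen rel-smooth over $Z_1$. This gives a model $Y=Z\times U^{\rm s}$. Restrict to the open set where $G_2$ acts freely, which contains $T$. Its quotient by $G_2$ is a stable $G_1$-variety, smooth over $Z_1$. It is a model of $T/G_2$, with the same normal bundle and tubular neighborhood. The data $\ov Y$, $\ov Y{}^*$, $\ov F$ and the section are unchanged, and so is the class.
\end{proof}

By the Thom isomorphism for $N_T$, the rational class $[M]^{\rm vir}$ of a model is the usual virtual class of the chart, that is, the Euler class of $F_T$ localized by $\psi$.

\section{The relative GW invariant in complex bordism}\label{s7}

To state the comparison with \cite{I} we need her perturbations. Let $\mathcal U$ be the universal curve over the part of the Deligne--Mumford space without automorphisms. A {\em logarithmic perturbation} $\nu$ is a compactly supported section of $\ov{\mathrm{Hom}}(T\mathcal U,T_X(-\log V))$ over $\mathcal U\times X$. Its image in $TX$ perturbs the holomorphic map equation. For adapted $J$, the map \eqref{subm} remains pseudoholomorphic for the perturbed almost complex structure on $\mathcal U\times\wt O$. So $(J,\nu)$ is $V$-compatible in the sense of \cite{I}. Below, {\em generic} means almost every element of a sufficiently large finite dimensional space of perturbations.

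\begin{theorem}\label{main} Let $V$ be a normal crossing divisor in a closed symplectic manifold $(X,\omega)$, and fix any $A,\chi,s$. For each adapted structure the moduli space $M=\oM_{A,\chi,s}(X,V)$ is compact, has a continuous map \eqref{stEv}, and carries a class $[M]_{MU}$ of dimension \eqref{dim}. Its image
\[
GW^{MU}_{A,\chi,s}(X,V)=(\st\times\Ev)_*[M]_{MU}\in MU_d\big(\oM_{\chi,\ell}\times\PP_s(NV)\big)
\]
has the following properties.
\begin{enumerate}[\rm (a)]
\item For a fixed assignment in Theorem \ref{T.res}, it depends only on $(X,V,\omega)$ and is invariant under deformations.
\item Its images $GW^{ku}$ in connective K-homology and $GW^\Z$ in integral homology are also independent of that assignment.
\item In $\check H_d(M;\Q)$, the image of $[M]_{MU}$ differs from the virtual class by a class supported on the points with nontrivial automorphisms.
\item Assume, as in \cite[Remark 2.2]{I}, that the stable map to $X$ underlying each point of $M$ has a stable domain without automorphisms. Let $\nu$ be a generic small logarithmic perturbation. Then the $(J,\nu)$-holomorphic maps with smooth domain and contact $s$ form an oriented $d$-manifold, which is compactified by strata of codimension at least two. The class $GW^\Z$ is the image of its fundamental class, as in \cite[Theorem 8.1]{I}.
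\end{enumerate}
\end{theorem}
\begin{proof} Compactness and the map \eqref{stEv} were established in Section \ref{s3} and \S\ref{S.general}. The class is given by Theorem \ref{T.class}, applied to the chart \eqref{chart}. By Proposition \ref{P.unique} it depends only on the adapted structure, and its image is locally constant along paths of adapted structures. Lemma \ref{L.adapted} now gives (a). Parts (b) and (c) are Lemma \ref{L.canonical}.

For (d), let $E$ be a finite dimensional space of perturbations on $\mathcal U\times X$ with values in $T_X(-\log V)\oplus\cx$. Pull them back to $W$ by stabilizing the domain, and let $G$ act trivially on $E$. We claim that a large enough $E$ is sufficient. If $V$ is simple, this holds because the domains embed in $\mathcal U$. Otherwise the domains in $\wh X$ may also contain trees of spheres that are contracted in $X$. By Lemma \ref{L.blowup}, the operator $D^t_w$ on such a tree is an extension of standard $\ov\partial$-operators on trivial bundles. An element of the dual of the cokernel which vanishes on the other components therefore vanishes on the trees as well. This proves the claim.

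This perturbation does not depend on $h$, so the solution space is $T'\times H$. The group acts properly on $T'$ near $P$, by the proof of Lemma \ref{L.compact}. As in Proposition \ref{P.unique}, a reduction removes $H$ and leaves the chart $(T',E,e)$. By (M1) we may replace the section $e$ by $e-e_0$, for small $e_0$. Let $M'$ be the new zero set, and let $\nu$ be the logarithmic component of $e_0$. The $\cx$ component of $e_0$ only changes the holomorphic structure of $L_0$. So, by Gromov compactness, the part $M'^\circ$ of $M'$ over $Z^\circ$ consists of all $(J,\nu)$-holomorphic maps with smooth domain and contact $s$. None of them has automorphisms.

Stratify $Z\setminus Z^\circ$ by smooth invariant subvarieties on which the curves have constant topological type. Over each stratum, and over $Z^\circ$, the space $T'$ is a smooth manifold with a smooth map to $E$. Take $e_0$ to be a common regular value. Then $M'^\circ$ is an oriented $d$-manifold, and $M'\setminus M'^\circ$ has dimension at most $d-2$. Hence $\check H^d(M';\Z)=H^d_c(M'^\circ;\Z)$. Since $M'$ has dimension at most $d$, the group $\check H_d(M';\Z)$ is the dual of this group. So an integral class is determined by its multiplicities along the components of $M'^\circ$. By Lemma \ref{L.canonical}(b), our class has the same multiplicities as the Euler class of the transverse section $e-e_0$, namely one.
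\end{proof}

The following consequence uses integrality in an essential way. For $V=\emptyset$, the relation between integer invariants and the order of the fundamental group is the subject of \cite{FOP}.

\begin{cor}\label{C.pi1} Let $X$ be connected. Consider connected genus zero domains with two ordinary marked points and one contact point, and assume $d=2\dim X$. Let $\mathsf n\in\Z$ be the degree of $GW^\Z$ over $X\times X$. If $\mathsf n\ne0$, then $\pi_1(X\setminus V)$ is finite and its order divides $\mathsf n$.
\end{cor}
\begin{proof} Put $X_0=X\setminus V$, and let $S\to X_0\times X_0$ be the connected covering formed by homotopy classes of paths in $X_0$. Its degree is the order of $\pi_1(X_0)$. Let $T_0\subset T$ be the open set where both ordinary marked points map to $X_0$. Over $Z^\circ$ the complement of the contact point is simply connected and maps to $X_0$. This lifts the evaluation map to $S$. Since $Z$ is normal, removing $Z\setminus Z^\circ$ does not disconnect it locally, and the same is true in $T$. So the lift extends to $T_0/G$.

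Represent the class by a closed manifold mapping to $T/G$, using the tubular retraction of a model. The part of this manifold over $X_0\times X_0$ maps properly to $S$, with some degree $\mathsf n'$. If the covering is finite, then $\mathsf n=\mathsf n'\,|\pi_1(X_0)|$. Otherwise the lift misses all but finitely many points of each fiber, so $\mathsf n'=0$ and $\mathsf n=0$.
\end{proof}

\begin{ex} Take $X=\PP^1$, $V=\{0,\infty\}$, and connected genus zero maps of degree $a>1$ with one contact point over each branch. The moduli space is the single regular point $z\mapsto z^a$, whose automorphism group has order $a$. Its virtual class is $1/a$. The orbit $P$ is its own model and has no free points, so $GW^{MU}=0$. In particular, the correction in Theorem \ref{main}(c) cannot be avoided by any integral theory.
\end{ex}

\begin{ex}\label{ex.sharp} Take $A=0$ and connected genus zero domains with three ordinary marked points. Then $M=X$ is regular and has no automorphisms, and the invariant is the diagonal $X\to X^3$. Let $X=\PP^2$. A closed spin 4-manifold has an even intersection form, so it has no map of degree one to $\PP^2$. Thus $GW^\Z$ does not lift to spin bordism, and hence not to special unitary or framed bordism.
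\end{ex}

\begin{rem} There is also a bordism invariant that refines the rational class. Replace $Z$ by its resolution $\wt Z$, to which the action of $G$ lifts by Theorem \ref{T.res}. Charts and moves pull back to $\wt Z$. Their models are now smooth, so each triple is a compact complex derived orbifold in the sense of \cite{Pa2}. The proof of Theorem \ref{T.class} relates any two of these triples by restrictions, stabilizations, homotopies and complex bundle isomorphisms. All of these preserve the class in derived orbifold complex bordism. We obtain a deformation invariant in that group. Since $\wt Z\to Z$ is birational, its rational fundamental class is the image of $[M]^{\rm vir}$.
\end{rem}

\subsection{Further directions} We have not proved a symplectic sum formula for these invariants, and the behavior of the free locus under splitting a curve suggests that such a formula will need correction terms. We also do not know how $GW^\Z$ and $GW^{ku}$ change when a stratum of $V$ is blown up. The rational algebraic invariants do not change \cite{AW}. The class $GW^{MU}$ does, because by Example \ref{ex.sharp} it determines the complex bordism class of $X$ when $V$ is simple.

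\end{document}
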